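# False discovery rates under arbitrary dependence: the critical dimension is $\exp(n^{1/2})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We test $p$ hypotheses using $n$ independent observations whose coordinates have arbitrary, unknown dependence. For sub-exponential data with $\log p\le\sqrt n/(\log n)^4$, we prove that the Simes test has asymptotic size at most $\alpha+C\alpha^{6/5}$, where $C$ is an absolute constant. Consequently the Benjamini–Hochberg procedure has asymptotic false discovery rate at most $q\log(1/q)+O(q)$, whatever the non-null p-values are. Both leading terms are optimal, and they are new even for Gaussian data, where they hold in every dimension. The exponent $1/2$ is also optimal. If $\log p/\sqrt n\to\infty$, the false discovery rate can tend to one at every nominal level, even when all entries are standard normal, all p-values are exact, and all correlations lie in $[0,n^{-1/2}]$.

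## 1. Introduction

Kosorok and Ma [1] asked how many genes can be tested with $n$ microarrays when nothing is assumed about the dependence between genes. Their aim was to justify false discovery rate (FDR) methods applied to marginal p-values. They proved that approximate p-values for means are uniformly consistent when $\log p=o(n^{1/2})$. For the FDR itself they could only appeal to weak-dependence conditions. We answer the FDR question without such conditions.

Given $m$ p-values, the Benjamini–Hochberg (BH) procedure [2] at level $q$ rejects the $R$ smallest, where $R$ is the largest $k$ with $P_{(k)}\le qk/m$, or $R=0$ if there is none. If $V$ of these are true nulls, then $\mathrm{FDP}=V/\max(R,1)$ and $\mathrm{FDR}=\mathbb E\,\mathrm{FDP}$. We write $p$ for the number of true nulls. The Simes statistic [3] of their p-values is
$$\mathrm{Simes}(P)=\min_{1\le k\le p}\ pP_{(k)}/k .$$

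### 1.1 Previous results

*Arbitrary p-values.* Benjamini and Yekutieli [4] proved $\mathrm{FDR}\le q$ under positive regression dependence, and $\mathrm{FDR}\le q\sum_{k\le m}1/k$ in general. The second bound is vacuous as $m\to\infty$.

*Non-Gaussian data.* Fan, Hall and Yao [5] showed that normal calibration of $t$-tests is accurate for $\log p=o(n^{1/3})$, and bootstrap calibration for $\log p=o(n^{1/2})$. Liu and Shao [6] proved FDR control in these ranges under independence or weak dependence.

*Jointly Gaussian statistics.* Su [7] asked whether the worst-case FDR tends to zero with $q$, uniformly in the dimension. Dobriban [8] showed that it can exceed $q$ for two-sided tests, and Lei [9] that it can be of order $q\sqrt{\log(1/q)}$. Zhang [10] proved the exact two-sided Simes inequality at sufficiently small levels in each fixed dimension, and under sparsity or block conditions.

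The best general result I know is due to Wei [11]. For every Gaussian correlation matrix, the Simes test has size at most $e\alpha$ for two-sided tests and $2e\alpha$ for one-sided tests. This gives FDR bounds with leading terms $eq\log(1/q)$ and $2eq\log(1/q)$. Wei leaves open whether $e$ can be reduced to one. The proof uses the symmetry and log-concavity of Gaussian measure.

### 1.2 New results

Write $\phi$ and $\bar\Phi$ for the standard normal density and survival function.

**Theorem 1.** There is an absolute constant $C_0$ with the following property. Let $Z$ be a Gaussian vector of any dimension with $N(0,1)$ margins. Let $P_j=\bar\Phi(Z_j)$ for all $j$, or $P_j=2\bar\Phi(|Z_j|)$ for all $j$. Then
$$\mathbb P\{\mathrm{Simes}(P)\le\alpha\}\le\alpha+C_0\alpha^{6/5},\qquad 0<\alpha<1 .$$

The main theorem removes joint Gaussianity. For each $n$, let $X_1,\dots,X_n$ be independent random vectors in $\mathbb R^{p}$, $p=p_n$. Assume that, for a fixed $B$,
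$$\mathbb EX_{ij}=0,\qquad \frac1n\sum_i\mathbb EX_{ij}^2=1,\qquad \mathbb Ee^{|X_{ij}|/B}\le2 . \tag{1}$$
These conditions concern only the margins. Put $Z_j=n^{-1/2}\sum_iX_{ij}$. We allow two kinds of one-sided p-values.

**(a) Exact tests.** Let $P_j=G_j(Z_j)$, where $G_j(z)=\mathbb P(Z_j\ge z)$. This includes one- and two-sample $z$-tests for data with normal margins and any copula. It also includes the sign test for medians of continuous margins.

**(b) Student tests.** Suppose the rows are identically distributed. Let $T_j$ be the $t$-statistic and $g_j=\mathbb EX_{1j}^3$. Let
$$P_j=\min\Big\{1,\ \bar\Phi(T_j)\exp\big(-\hat g_j(T_j)_+^3/(3\sqrt n)\big)\Big\},$$
where $\max_j|\hat g_j-g_j|\,(\log 2p)^{3/2}=o_P(\sqrt n)$. The ordinary test, $\hat g_j=0$, qualifies if the skewnesses vanish or if $\log p=o(n^{1/3})$. For uniformly bounded data and $\log p=o(\sqrt n)$, the sample skewness qualifies, by Hoeffding's inequality.

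A two-sided p-value is twice the smaller of the one-sided p-values computed from $X$ and $-X$, capped at one.

**Theorem 2.** Assume (1) and $\log p\le\sqrt n/(\log n)^4$. For one- or two-sided p-values of type (a) or (b), and every $\alpha\in(0,1)$,
$$\limsup_{n\to\infty}\ \mathbb P\{\mathrm{Simes}(P)\le\alpha\}\le\alpha+C_0\alpha^{6/5}.$$
The constant $C_0$ does not depend on $B$.

The sequence of distributions is arbitrary, so the conclusion is uniform over all dependence structures.

**Corollary.** Suppose the true-null p-values are as in Theorem 1. Add any number of non-null p-values, depending on them in any way. Then BH satisfies
$$\mathbb P(\mathrm{FDP}\ge x)\le \frac qx+C_0\Big(\frac qx\Big)^{6/5},\qquad \mathrm{FDR}\le q\log\frac1q+(1+5C_0)q .$$
In the setting of Theorem 2, the same bounds hold for the upper limits as $n\to\infty$.

*Proof.* This is Su's linking argument [7]. If $V\ge xR>0$, the $V$th smallest null p-value is at most $qR/m\le (q/x)V/p$. Hence $\mathrm{Simes}(P)\le q/x$. Integrating over $x\in[q,1]$ and adding $q$ gives the FDR bound. For upper limits use Fatou's lemma. ∎

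Neither leading term can be improved. Independent uniform p-values give Simes size $\alpha$. With suitably chosen non-null p-values they give FDR $(1-o(1))q\log(1/q)$ as $q\to0$ [7]. The exponent $1/2$ cannot be improved either.

**Theorem 3.** Suppose $\log p_n/\sqrt n\to\infty$. There are distributions on $\mathbb R^{p_n}$ with $N(0,1)$ margins and pairwise correlations in $[0,n^{-1/2}]$ such that, for $n$ i.i.d. observations, the exact one- or two-sided $z$-test p-values satisfy $\mathrm{Simes}(P)\to0$ in probability. All nulls are true, so $\mathrm{FDR}\to1$ for every $q\in(0,1)$.

For Gaussian data with the same covariance, one-sided BH has FDR at most $q$ [4]. So the failure in Theorem 3 comes neither from miscalibration nor from correlation.

Theorem 2 does not follow from a high-dimensional central limit theorem. For skewed data, Gaussian approximation of the maximum already fails at $\log p\asymp n^{1/3}$, even with independent coordinates.

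### 1.3 Method

We prove a maximal inequality that needs neither symmetry nor log-concavity. Its hypothesis is that conditioning on a small $P_j$ can be imitated by moving from a typical point along a path on which every $-\log P_k$ is convex. Gaussian vectors have such paths. For general data we match three moments with a multiplier model, and build the paths there from a Stein kernel.

Writing a first crossing as a sum over the rejected hypotheses goes back to [4]. Convexity of $-\log P_k$ is central in [11]. Third-moment-matching multipliers appear in [12, 13], and the soft-maximum Lindeberg method in [14, 15]. The counterexample uses sparse normal mixtures at the Ingster–Donoho–Jin detection boundary [16].

## 2. A maximal inequality

For a vector of scores $x\in[0,\infty)^p$, let $x_{[1]}\ge\dots\ge x_{[p]}$ be its ordered entries. Let $F_x(b)=p^{-1}\#\{j:x_j\ge b\}$, and put
$$S(x)=\max_k\{x_{[k]}+\log(k/p)\}=\log\sup_{b\in\mathbb R}e^bF_x(b).$$
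If $x_j=-\log P_j$, then $S(x)=-\log\mathrm{Simes}(P)$. Fix a constant $b_0\ge2$. In this section $C$ depends only on $b_0$.

**Definition.** Let $\nu$ be a measure of mass at most one with bounded support in $[0,\infty)^p$, and let $\eta\in[0,1]$. We say that $\nu$ has *convex rays with defect* $\eta$ if, for each $j$, there is a measure $\Pi_j$ of mass at most one on continuous paths $\gamma:[0,s_\gamma]\to[0,\infty)^p$ with the following properties.

- **(R1)** Every coordinate $\gamma_k$ is convex, and $s^2/4\le\gamma_j(s)\le s^2$ whenever $\gamma_j(s)\ge b_0$.
- **(R2)** The law of $\gamma(0)$ under $\Pi_j$ is at most $2\nu$.
- **(R3)** For every measurable $0\le f\le1$ that vanishes on $\{x_j<b_0\}$,
$$\int f(x)e^{x_j}\,d\nu\le\eta+(1+\eta)\int\!\!\int f(\gamma(s))\,d\gamma_j(s)\,d\Pi_j(\gamma).$$

By (R1), $\gamma_j(0)<b_0$, so $\gamma_j$ is strictly increasing on $\{\gamma_j\ge b_0\}$.

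**Proposition 4.** If $\nu$ has convex rays with defect $\eta$, then for $0<\alpha<1$,
$$\nu\{S\ge\log(1/\alpha)\}\le\alpha(1+C\eta+C\alpha^{1/5}).$$

### 2.1 Averaged order statistics

Let $Q_x(v)=x_{[\lceil pv\rceil]}$ for $0<v\le1$. For $u\ge0$ and $0<\varepsilon\le1$ define
$$Y_u^\varepsilon(x)=\frac{1}{\varepsilon e^{-u}}\int_{(1-\varepsilon)e^{-u}}^{e^{-u}}Q_x(v)\,dv-u,\qquad Y_u=Y_u^1 .$$
These functions are continuous in $(u,x)$. They satisfy $Y^\varepsilon_u\le Y_u$ and $S\le\max_uY_u^\varepsilon$. For a path $\gamma$ put
$$A_u^\varepsilon=Y_{u+\log(1/\varepsilon)}(\gamma(0))+\log(1/\varepsilon).$$
For $\varepsilon<1$ the function $Y_u^\varepsilon$ need not be convex. The next lemma is the substitute.

**Lemma 5.** If $\gamma$ has convex coordinates and $A\ge A_u^\varepsilon$, then $s\mapsto\{Y^\varepsilon_u(\gamma(s))-A\}/s$ is nondecreasing.

*Proof.* Write $Y(s)=Y_u^\varepsilon(\gamma(s))$. Then $Y(s)+u=\sum_kw_k\gamma_k(s)$, where the weights depend only on the ordering of the coordinates and satisfy
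$$\sum_k w_k=1,\qquad 0\le w_k\le (p\varepsilon e^{-u})^{-1}.$$
The function $Y$ is locally Lipschitz in the interior of its domain, and there are finitely many orderings. Hence $Y'(s)=\sum_kw_k\gamma_k'(s)$ almost everywhere.

Convexity gives $s\gamma_k'(s)\ge\gamma_k(s)-\gamma_k(0)$. By the bound on the weights, $\sum_kw_k\gamma_k(0)$ is at most the average of $Q_{\gamma(0)}$ over $(0,\varepsilon e^{-u}]$, which equals $A_u^\varepsilon+u$. Thus $sY'\ge Y-A$ almost everywhere. ∎

### 2.2 From crossings to paths

Let $U_i=[2^i-1,2^{i+1}-1]$ for $i\ge0$. A *block* is a finite union of consecutive $U_i$. Fix a partition of $[0,\infty)$ into blocks, up to endpoints, and a Borel set $E_U$ of score vectors for each block $U$. Also fix $\varepsilon\in(0,1]$ and $y_0\ge b_0+1$, and put $I=[y_0,y_0+\varepsilon]$. For $y\in I$ let
$$T_{U,y}(x)=\min\{u\in U:Y_u^\varepsilon(x)\ge y\},\qquad\min\emptyset=\infty .$$
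Set
$$(c,\vartheta,K)=\begin{cases}(y_0,\ 1,\ (1-\varepsilon)^{-1}),&\varepsilon<1,\\ (y_0-1,\ 1/2,\ 4),&\varepsilon=1,\end{cases}$$
and let $k(r)=\vartheta e^{-\vartheta r}\mathbf 1\{r\ge0\}$. Whenever $T=T_{U,y}(x)$ is finite,
$$1\le Ke^{-y_0}\,\frac1p\sum_je^{x_j}k(x_j-c-T). \tag{2}$$
For $\varepsilon<1$, this says $F_x(T+y_0)\ge(1-\varepsilon)e^{-T}$, which follows from $Y^\varepsilon_T\ge y_0$. For $\varepsilon=1$, it follows from $p^{-1}\sum_j(x_j-c-T)_+\ge e^{-T}$ and $re^{-r}\le(2/e)e^{-r/2}$.

We can write $k(r)=\mathbb E_d[d^{-1}\mathbf 1\{0\le r<d\}]$, where $d$ has the Gamma distribution with shape $2$ and rate $\vartheta$. Blocks have length at least one, so $\sum_Uk(x_j-c-T_{U,y})\le C$. Multiply (2) by $\mathbf 1_{E_U}$, sum over $U$, apply (R3), and average over $y\in I$. This gives
$$\sum_U\frac1\varepsilon\int_I\nu\big(E_U\cap\{T_{U,y}<\infty\}\big)\,dy\le Ke^{-y_0}\Big\{C\eta+\frac{1+\eta}{p}\sum_j\int\mathbb E_d\sum_U\Gamma_U\,d\Pi_j\Big\}, \tag{3}$$
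where
$$\Gamma_U=\frac1{\varepsilon d}\int_I\int\mathbf 1\big\{\gamma(s)\in E_U,\ 0\le\gamma_j(s)-c-T_{U,y}(\gamma(s))<d\big\}\,d\gamma_j(s)\,dy .$$

Fix $j$, $\gamma$ and $d$. Call $(s,u)$ a *hit* in $U$ if
$$u\in U,\qquad\gamma(s)\in E_U,\qquad Y^\varepsilon_u(\gamma(s))\ge y_0,\qquad 0\le\gamma_j(s)-c-u<d .$$
Put $A_U=\max_{u\in U}A_u^\varepsilon$.

**Lemma 6.** If $U$ consists of at most $J$ of the intervals $U_i$, then
$$\Gamma_U\le\sup_{\text{hits in }U}\min\Big\{1,\frac{Y_u^\varepsilon(\gamma(s))-y_0}{\varepsilon}\Big\}+\frac{C\{J+\log(2+d)\}}{\varepsilon}(A_U-y_0)_+ ,$$
where an empty supremum is zero.

*Proof.* Only values of $\gamma_j(s)$ in $[\min U+c,\ \max U+c+d]$ contribute. The operation $d^{-1}\int d\gamma_j$ is an average of sums over lattices of spacing $d$. Fix such a lattice. Let $s_1<\dots<s_r$ be the times at which $\gamma_j$ takes its lattice values in this range, and put $u_i=\gamma_j(s_i)-c$. By (R1),
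$$\log(s_r/s_1)\le C\{J+\log(2+d)\}.$$

Let $M(u,s)=\max\{Y^\varepsilon_{u'}(\gamma(s)):u'\in U,\ u'\le u\}$, with $\max\emptyset=-\infty$. Index $i$ is counted at level $y$ exactly when $\gamma(s_i)\in E_U$ and
$$M(u_i-d,s_i)<y\le M(u_i,s_i).$$
A counted index gives a hit with $Y_u^\varepsilon\ge y$. After averaging over $y$, the first counted index therefore contributes at most the first term of the lemma.

Since $M$ is nondecreasing in $u$, between any two successive counted indices there is a step $i\to i+1$ with
$$M(u_i,s_{i+1})<y\le M(u_i,s_i). \tag{4}$$
By Lemma 5, $\{M(u_i,s)-A_U\}/s$ is nondecreasing in $s$. So (4) forces $a:=A_U-M(u_i,s_i)>0$ and $a\le A_U-y<a\,s_{i+1}/s_i$. The integral of $1/(A_U-y)$ over these $y$ is at most $\log(s_{i+1}/s_i)$. Hence the set of such $y$ in $I$ has measure at most $(A_U-y_0)_+\log(s_{i+1}/s_i)$. Summing over $i$ gives the second term. ∎

### 2.3 Summability over scales

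Let $M_i=\max_{u\in U_i}Y_u$ and
$$D(y)=\sum_{i\ge0}\int(M_i-y)_+\,d\nu .$$
Because $\nu$ has bounded support, $D$ is finite and vanishes for large $y$.

**Lemma 7.** There is $y_*$, depending only on $b_0$, such that $D(y)\le Cye^{-y}$ for $y\ge y_*$.

*Proof.* Apply (3) with $\varepsilon=1$, the blocks $U_i$, and
$$E_{U_i}=\{M_h<2y_0+i-h\text{ for all }h<i\}.$$
We have
$$\sum_i\nu(E_{U_i}^c)\le\sum_h\sum_{k\ge1}\nu(M_h\ge2y_0+k)\le D(2y_0).$$
So the left side of (3) is at least $D(y_0)-D(y_0+1)-D(2y_0)$.

Fix $j,\gamma,d$, and put $\bar A_h=\max\{y_0,M_h(\gamma(0))\}$. If there are no hits, all $\Gamma_{U_h}$ vanish. Otherwise let $U_i$ be the last block with a hit, and let $s'$ be the time of such a hit. For any hit $(s,u)$ in $U_h$, $h\le i$, (R1) gives
$$s/s'\le C\sqrt{y_0+d}\;2^{-(i-h)/2}.$$
If $h<i$ and $s\le s'$, then Lemma 5 and $\gamma(s')\in E_{U_i}$ give
$$Y_u(\gamma(s))-\bar A_h\le(s/s')(y_0+i-h).$$
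It follows that the first term in Lemma 6 for $U_h$ is at most
$$(\bar A_h-y_0)+\min\big\{1,\ C(y_0+i-h)\sqrt{y_0+d}\;2^{-(i-h)/2}\big\}.$$
This also covers $h=i$ and $s>s'$, since the minimum then equals one. Summing over $h$,
$$\sum_h\Gamma_{U_h}\le C\log(y_0+d)+C\log(2+d)\sum_h\big(M_h(\gamma(0))-y_0\big)_+ .$$
By (R2) and (3),
$$D(y_0)-D(y_0+1)\le D(2y_0)+Ce^{-y_0}\{y_0+D(y_0)\}.$$

Sum this over $y_0=y,y+1,\dots$, using that $D$ is nonincreasing. For $y\ge y_*$ the term $Ce^{-y}D(y)$ can be absorbed on the left, leaving
$$D(y)\le2\sum_{k\ge0}D(2y+2k)+Cye^{-y}.$$
If $y_*$ is large enough, the finite number $\Theta=\sup_{y\ge y_*}D(y)e^y/y$ therefore satisfies $\Theta\le\Theta/2+C$. ∎

### 2.4 Proof of Proposition 4

We may assume that $\alpha$ is small. Put
$$y=\log(1/\alpha),\qquad\varepsilon=\alpha^{1/4},\qquad y_0=y-\varepsilon,\qquad J=\lceil\alpha^{-1/4}\rceil .$$
For every block take $E_U=E=\{\max_uY_u<2y\}$. By Lemma 7, $\nu(E^c)\le D(2y-1)\le Cy\alpha^2$.

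Group the $U_i$ into blocks by cutting at the indices in one residue class modulo $J$. For each of the $J$ choices, the left side of (3) is at least $\nu(E\cap\{S\ge y\})$. We average (3) over these choices. Given $j,\gamma,d$, call a block *light* if $A_U\le y_0-1$, and *heavy* otherwise.

*Heavy blocks.* For these, Lemma 6 gives
$$\Gamma_U\le C\varepsilon^{-1}\{J+\log(2+d)\}(A_U-y_0+2)_+ .$$
Each $U_i$ meets at most $Cy$ of the translates $U+\log(1/\varepsilon)$. By (R2) and Lemma 7, the heavy blocks contribute to $\int\mathbb E_d\sum_U\Gamma_U\,d\Pi_j$ at most
$$C\varepsilon^{-1}Jy\,D\big(y_0-2-\log(1/\varepsilon)\big)\le CJy^2\alpha\varepsilon^{-2}\le Cy^2\alpha^{1/4}.$$

*Light blocks.* Let $\mathcal A$ be the set of $u$ that occur in a hit and satisfy $A_u^\varepsilon\le y_0-1$. This set does not depend on the grouping. By Lemma 6, a light block has $\Gamma_U\le\mathbf 1\{U\cap\mathcal A\neq\emptyset\}$.

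Let $(s,u)$ and $(s',u')$ be hits with $u,u'\in\mathcal A$. If $s\le s'$, then Lemma 5 and $\gamma(s')\in E$ give
$$1\le Y_u^\varepsilon(\gamma(s))-(y_0-1)\le2y\,s/s'.$$
So $s'\le2ys$ in every case. By (R1),
$$u'+1\le\gamma_j(s')\le16y^2\gamma_j(s)\le16y^2(y+d)(u+1).$$
Thus $\mathcal A$ meets only a run of at most $C\log(y+d)$ consecutive intervals $U_i$. Averaged over the groupings, it meets at most $1+C\log(y+d)/J$ blocks.

Combining the two estimates,
$$\nu\{S\ge y\}\le Cy\alpha^2+\frac{e^\varepsilon\alpha}{1-\varepsilon}\big\{C\eta+(1+\eta)(1+Cy^2\alpha^{1/4})\big\}.$$
Since $y^2\alpha^{1/4}\le C\alpha^{1/5}$, the proposition follows. ∎

## 3. Proof of Theorem 1

If $k$ two-sided p-values are at most $\alpha k/p$, then $k$ of the corresponding $2p$ one-sided p-values are at most $\alpha k/(2p)$. So it suffices to treat one-sided tests, here and in Theorem 2.

Let $\Lambda=-\log\bar\Phi$, which is increasing and convex, and apply it to vectors coordinatewise. Let $\Sigma$ be the covariance of $Z$ and $\Omega=(-\infty,z_*]^p$. Let $\nu$ be the law of $\Lambda(Z)$ restricted to the event $Z\in\Omega$.

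To define $\Pi_j$, condition on $|Z_j|\le1$, discard the event $Z\notin\Omega$, and set
$$\gamma(s)=\Lambda(Z+s\Sigma_{\cdot j})$$
until the line leaves $\Omega$. Since $\Lambda(z)\sim z^2/2$, (R1) holds with a large absolute constant $b_0$. Since $\mathbb P(|Z_j|\le1)>1/2$, (R2) holds.

The residual $W=Z-Z_j\Sigma_{\cdot j}$ is independent of $Z_j$, and $e^{\Lambda}\phi=\Lambda'$. Hence
$$\int fe^{x_j}\,d\nu=\mathbb E\Big[\int f\big(\Lambda(W+t\Sigma_{\cdot j})\big)\mathbf 1_\Omega(W+t\Sigma_{\cdot j})\,d\Lambda(t)\ \Big|\ |Z_j|\le1\Big].$$
Only $t>1$ contributes. Discarding $Z\notin\Omega$ changes the right side by at most $\eta=2\Lambda(z_*)\,p\,\bar\Phi(z_*)$. This proves (R3). Apply Proposition 4 and let $z_*\to\infty$. ∎

## 4. Proof of Theorem 2

Put
$$\ell=\log n,\qquad L=\sqrt n/\ell^4,\qquad z_*=4\sqrt L,\qquad\Omega=(-\infty,z_*]^p .$$
After the reduction to one-sided tests, $\log p\le2L$. We may assume $y=\log(1/\alpha)>2$. In this section $C$ may depend on $B$, $n$ is large, and all error terms are uniform in $j$. Bernstein's inequality gives $\mathbb P(\max_j|Z_j|>z_*)\le2pe^{-z_*^2/3}\le e^{-L}$.

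### 4.1 Convex scores

Let $\kappa_j=\mathbb EZ_j^3=O(n^{-1/2})$. We use Cramér's theorem in the following form [17, 18]: under (1), uniformly for $0\le z\le z_*=o(n^{1/4})$,
$$\mathbb P(Z_j\ge z)=\bar\Phi(z)\,e^{\kappa_jz^3/6}\,(1+o(1)). \tag{5}$$

Fix a smooth function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $z\le z_*$ put
$$\Lambda_j(z)=\Lambda(z)-\kappa_j\chi(z)z^3/6 .$$
On $[0,\infty)$, $\Lambda''$ is bounded below by a positive constant. So $\Lambda_j$ is positive, increasing and convex. Extend it to $\mathbb R$ by smoothly cutting off its second derivative over $[z_*,z_*+1]$. Its first four derivatives are then bounded by $Cz_*$. Write $\boldsymbol\Lambda(z)=(\Lambda_j(z_j))_{j\le p}$.

**Lemma 8.** Let $x',x$ be random score vectors. Let $\rho_n\to0$, and let $\mathcal E_n$ be events whose probability tends to one. Suppose that for all $j$ and all $b\in[1,3L]$,
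$$\mathbb P(x_j'\ge b,\ x_j<b-\rho_n,\ \mathcal E_n)\le e^{-b}/n .$$
Then $\mathbb P\{S(x')\ge y\}\le\mathbb P\{S(x)\ge y'\}+o(1)$ for all fixed $y>y'>1$.

*Proof.* If $S(x')\ge y$, then $e^bF_{x'}(b)\ge e^y$ for some $b\in[y,y+\log p]$. Round $b$ down to the grid $\ell^{-1}\mathbb Z$, losing a factor of at most $e^{1/\ell}$. There are at most $\sqrt n$ grid points in $[1,3L]$. By Markov's inequality, with probability $1-o(1)$ all of them satisfy $e^bF_{x'}(b)\le e^bF_x(b-\rho_n)+1/\ell$. ∎

When the conclusion of Lemma 8 holds, we say that $x'$ *may be replaced by* $x$.

**Lemma 9.** Let $H_i\ge0$ be a function of $X_{ij}$. Suppose $\mathbb E[e^{\theta X_{ij}}H_i]\le(1+C/n)\,\mathbb Ee^{\theta X_{ij}}$ for all $i$ and all $0\le\theta\le z_*/\sqrt n$. Then for $b\le3L$,
$$\mathbb E\Big[\prod_iH_i;\ \Lambda_j(Z_j)\ge b\Big]\le Cz_*e^{-b}.$$

*Proof.* Choose $z\in[0,z_*]$ with $\Lambda_j(z)=\max(b,\log2)$, and bound the indicator by $e^{z(Z_j-z)}$. The expectation is at most
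$$Ce^{-z^2}\mathbb Ee^{zZ_j}=C\exp\{-z^2/2+\kappa_jz^3/6+O(z^4/n)\}\le Cz_*e^{-\Lambda_j(z)}.\qquad∎$$

We claim that $(-\log P_j)_j$ may be replaced by $\boldsymbol\Lambda(Z)$. In case (a) this is immediate from (5) and Lemma 8.

For case (b), fix $K=K(B)$ so large that truncating $X_{ij}$ at $K\ell$ changes its first three moments by $O(n^{-10})$. Put
$$W_j=\frac1n\sum_iX_{ij}^2\mathbf 1\{|X_{ij}|\le K\ell\}-1 .$$
By Bernstein's inequality, with probability tending to one, $|Z_j|\le z_*$ and $|W_j|\le Cz_*/\sqrt n$ for all $j$. Work on this event. The sample variance is at least $1+W_j-z_*^2/n$. In particular $\max_j(T_j)_+=O_P(\sqrt{\log2p})$, so replacing $\hat g_j$ by $g_j$ changes all scores by $o_P(1)$. We make this replacement.

If $Z_j\le0$, the score is below $1$. If $Z_j>0$, then $T_j\le Z_j-Z_jW_j/2+O(z_*^3/n)$. Put
$$N_j=\sqrt n\,W_j-g_jZ_j=n^{-1/2}\sum_ih(X_{ij}),\qquad h(x)=x^2\mathbf 1\{|x|\le K\ell\}-1-g_jx .$$
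Taylor's formula, with $\Lambda'(z)=z+O(1)$ for $z\ge0$ and $\kappa_j=g_j/\sqrt n$, gives
$$-\log P_j\le\Lambda_j(Z_j)-\frac{Z_j^2N_j}{2\sqrt n}+o(1)\le\Lambda_j(Z_j)+8\ell^{-4}(N_j)_-+o(1). \tag{6}$$

Both $\mathbb Eh(X_{1j})$ and $\mathbb E[X_{1j}h(X_{1j})]$ are $O(n^{-10})$. So the mean of $h$ under the tilt $e^{\theta X_{1j}}$ is $O(\theta^2+n^{-10})=O(n^{-1/2})$. Also $-h(x)\le1+C|x|$. Hence Lemma 9 applies to $H_i=e^{-h(X_{ij})/\sqrt n}$ and gives
$$\mathbb P\{\Lambda_j(Z_j)\ge b',\ N_j\le-k\}\le Cz_*e^{-b'-k}.$$
Sum this over integers $k\ge\lfloor\ell^2\rfloor$, with $b'=b-1-8\ell^{-4}(k+1)$. The sum is at most $e^{-b}/n$. When $(N_j)_-\le\ell^2$, the error in (6) is $o(1)$. Lemma 8 now proves the claim.

Next, let $\tilde X_{ij}$ be $X_{ij}\mathbf 1\{|X_{ij}|\le K\ell\}$ minus its mean, and let $\tilde Z=n^{-1/2}\sum_i\tilde X_i$. Apply Lemma 9 with $H_i=1+n^3\mathbf 1\{|X_{ij}|>K\ell\}$, enlarging $K$ if necessary. This gives
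$$\mathbb P\{\Lambda_j(Z_j)\ge b,\ \max_i|X_{ij}|>K\ell\}\le e^{-b}/n .$$
If no entry of column $j$ is truncated, then $|Z_j-\tilde Z_j|\le n^{-9}$. So $\boldsymbol\Lambda(Z)$ may be replaced by $\boldsymbol\Lambda(\tilde Z)$.

### 4.2 Matching three moments

Fix a smooth positive density $\varrho$ that equals $\phi$ outside a compact set and has mean $0$, variance $1$ and third moment $\mu\in(0,1]$. For example, subtract from $\phi$ a small multiple of the third derivative of a nonnegative bump function.

Let $\xi_i\sim\varrho$ and $\delta_i\sim\mathrm{Bernoulli}(\mu^2)$ be independent of each other and of the data. Put
$$a_{ij}=\frac{\delta_i\tilde X_{ij}}{\mu\sqrt n},\qquad Z_j^\circ=\sum_ia_{ij}\xi_i .$$
Then $|a_{ij}|\le C\ell/\sqrt n$. The vectors $(a_{ij}\xi_i)_j$ and $\tilde X_i/\sqrt n$ have the same mixed moments up to order three.

**Lemma 10.** $\boldsymbol\Lambda(\tilde Z)$ may be replaced by $\boldsymbol\Lambda(Z^\circ)$.

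*Proof.* Fix $y>y'>1$ and a large constant $\omega$. Let $\psi(t)=1/(1+e^{-t})$, the distribution function of a logistic variable $\zeta$. For $b\in\omega^{-1}\mathbb Z\cap[0,3L]$ put
$$r_b(z)=\frac{e^b}p\sum_j\psi\big(\omega(\Lambda_j(z_j)-b)+\sqrt\omega\big),\qquad \bar S(z)=\frac1{\omega\ell}\log\sum_br_b(z)^{\omega\ell}.$$
With $x=\boldsymbol\Lambda(z)$,
$$\psi(\sqrt\omega)\,e^bF_x(b)\le r_b(z)\le e^{S(x)}\,\mathbb Ee^{(\sqrt\omega-\zeta)/\omega}.$$
There are at most $n$ grid points. Hence $\bar S\le S(x)+\epsilon_\omega$, and $S(x)\ge y$ implies $\bar S\ge y-\epsilon_\omega$, where $\epsilon_\omega\to0$ as $\omega\to\infty$. For large fixed $\omega$ there is therefore a smooth step function $G$, not depending on $n$, with
$$\mathbf 1\{S(x)\ge y\}\le G(\bar S(z))\le\mathbf 1\{S(x)\ge y'\}.$$

We use the following consequence of the chain rule. Suppose functions $f_k$ of one variable satisfy $|f_k^{(r)}|\le CM^r$ for $1\le r\le4$, and let $\beta\ge1$. Then the $r$th derivative of $\beta^{-1}\log\sum_ke^{\beta f_k}$ is bounded by $C'\beta^{r-1}M^r$, regardless of the number of terms.

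The derivatives of $\log\psi$ are bounded. Apply this fact along a direction $v$ with $M=z_*\|v\|_\infty$, first to $\log r_b$ and then to $\bar S$. The fourth derivative of $G\circ\bar S$ along $v$ is at most $C\ell^3z_*^4\|v\|_\infty^4$, where $C$ now also depends on $\omega$ and $G$.

Replace the $n$ summands one at a time and expand to third order. The moments match, so
$$|\mathbb EG(\bar S(\tilde Z))-\mathbb EG(\bar S(Z^\circ))|\le Cn\,\ell^3z_*^4(\ell/\sqrt n)^4=O(1/\ell).\qquad∎$$

### 4.3 Rays in the multiplier model

Let $\nu$ be the law of $\boldsymbol\Lambda(Z^\circ)$ restricted to $Z^\circ\in\Omega$. Bernstein's inequality again gives $\mathbb P(Z^\circ\notin\Omega)\le e^{-L}$.

**Lemma 11.** The measure $\nu$ has convex rays with defect $o(1)$, for an absolute constant $b_0$.

*Proof.* **A one-dimensional expansion.** Let
$$\tau(x)=\frac1{\varrho(x)}\int_x^\infty t\varrho(t)\,dt$$
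be the Stein kernel of $\varrho$. It is smooth and equals $1$ outside a compact set. It satisfies $(\tau\varrho)'=-x\varrho$, so $\mathbb E\tau(\xi)=1$ and $\mathbb E\xi\tau(\xi)=\mu/2$.

For small $h$, the map $x\mapsto x+h\tau(x)$ is a diffeomorphism of $\mathbb R$, and
$$w(h,x):=\log\frac{\varrho(x+h\tau(x))(1+h\tau'(x))}{\varrho(x)}=-hx+h^2w_2(x)+h^3w_3(x)+O(h^4).$$
For large $|x|$ we have exactly $w=-hx-h^2/2$. So $w_2,w_3$ are bounded and the remainder is uniform in $x$.

A change of variables gives $\mathbb Ee^{w(h,\xi)}=1$ and $\mathbb E[(\xi+h\tau(\xi))e^{w(h,\xi)}]=0$. The coefficient of $h^2$ in the second identity gives $\mathbb E\xi w_2(\xi)=\mathbb E\xi\tau(\xi)-\mu/2=0$. The coefficients of $h^2$ and $h^3$ in the first then give
$$\mathbb Ew_2(\xi)=-\tfrac12,\qquad\mathbb Ew_3(\xi)=\mu/6. \tag{7}$$

**The change of variables.** Fix $j$, and write $a_i=a_{ij}$ and $\kappa=\kappa_j$. For $0\le s\le2z_*$, conditionally on the array $(a_{ik})$, transform
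$$\xi_i\mapsto\xi_i+sa_i\tau(\xi_i),\qquad i=1,\dots,n.$$
This moves $Z^\circ$ along the straight line $Z^\circ+sv$, where $v_k=\sum_ia_{ik}a_i\tau(\xi_i)$. For every measurable $F\ge0$,
$$\mathbb EF(Z^\circ)=\mathbb E[F(Z^\circ+sv)J_s],\qquad J_s=\exp\sum_iw(sa_i,\xi_i). \tag{8}$$

Put
$$\Delta=4z_*^2\,|v_j-1|+4z_*^2\Big|\sum_ia_i^2w_2(\xi_i)+\frac12\Big|+8z_*^3\Big|\sum_ia_i^3w_3(\xi_i)-\frac\kappa6\Big| .$$
By (7) and moment matching, the three quantities inside absolute values have mean $O(n^{-9})$. By Hoeffding's inequality, each term of $\Delta$ is sub-Gaussian with scale at most $Cz_*^2\ell^2/\sqrt n\le C\ell^{-2}$. So the event $\mathcal G=\{\Delta\le1/\ell,\ Z^\circ\in\Omega\}$ satisfies
$$\mathbb E[e^\Delta;\mathcal G^c]\le Ce^{-\ell^2/C}. \tag{9}$$

Write $z=Z^\circ_j+sv_j$ and $u=z-s$. Since $z_*^4\sum_ia_i^4=O(\ell^{-4})$, the expansion of $w$ gives
$$J_s\le\exp\{-su-s^2/2+\kappa s^3/6+\Delta+o(1)\}.$$
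If $|u|\le1$ and $1\le z\le z_*$, then $\kappa(z^3-s^3)=o(1)$. Therefore
$$e^{\Lambda_j(z)}\phi(u)J_s\le(1+o(1))\,e^\Delta\frac{\phi(z)}{\bar\Phi(z)}=(1+o(1))\,e^\Delta\Lambda_j'(z). \tag{10}$$

**Verification of (R1)–(R3).** Let $c_1=\int_{-1}^1\phi$, and let $f$ be as in (R3). For large $b_0$, only $1\le Z_j^\circ\le z_*$ contributes to $\int fe^{x_j}d\nu$. On that event,
$$1=\frac1{c_1}\int_0^{2z_*}\phi(Z_j^\circ-s)\,\mathbf 1\{|Z^\circ_j-s|\le1\}\,ds .$$
Insert this identity, apply (8) for each $s$, and use (10). With $\gamma(s)=\boldsymbol\Lambda(Z^\circ+sv)$,
$$\int fe^{x_j}d\nu\le\frac{1+o(1)}{c_1}\,\mathbb E\Big[e^\Delta\int_0^{2z_*}f(\gamma(s))\,\mathbf 1\{Z^\circ+sv\in\Omega,\ |u|\le1\}\,\Lambda_j'(z)\,ds\Big].$$
The inner integral is at most $Cz_*^2$, so by (9) the event $\mathcal G^c$ contributes $o(1)$. On $\mathcal G$ we have $e^\Delta=1+o(1)$ and $\Lambda_j'(z)\,ds=(1+o(1))\,d\gamma_j(s)$. Also on $\mathcal G$, $|u|\le1$ implies $|Z^\circ_j|\le1+1/\ell$.

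Define $\Pi_j$ by conditioning on $|Z^\circ_j|\le1+1/\ell$, discarding $\mathcal G^c$, and running $\gamma$ until $Z^\circ+sv$ leaves $\Omega$. By the central limit theorem, the conditioning event has probability $c_1+o(1)>1/2$. This proves (R2) and (R3).

Each $\gamma_k$ is a convex function of an affine function of $s$. Finally, $\gamma_j(s)=(1+o(1))\Lambda(Z_j^\circ+sv_j)$ with $|Z^\circ_j|\le2$ and $v_j=1+o(1)$. So (R1) holds with an absolute $b_0$. ∎

By the three replacements above, Lemma 11 and Proposition 4, for every $y'\in(1,y)$,
$$\limsup_n\mathbb P\{\mathrm{Simes}(P)\le\alpha\}\le\limsup_n\nu\{S\ge y'\}\le e^{-y'}(1+C_0e^{-y'/5}).$$
Letting $y'\uparrow y$ proves Theorem 2. ∎

## 5. Proof of Theorem 3

Latent variables can change both the conditional mean and the conditional variance of an entry. At thresholds $t\asymp n^{1/4}$, the two effects can combine into a parabola in $t$. We use this to give each of many thresholds its own independent chance of producing a rejection.

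### 5.1 A product that fluctuates only at its critical parameter

For large $\sigma$, put $\pi_\sigma=e^{-\sigma^2}$ and $R=\lceil1/\bar\Phi(3\sigma/2)\rceil$. For independent standard normals $W_1,\dots,W_R$ and $0<\rho\le1$, let
$$H(\rho)=\prod_{r=1}^R(1-\pi_\sigma+V_r),\qquad V_r=\pi_\sigma e^{\rho\sigma W_r-\rho^2\sigma^2/2}.$$

**Lemma 12.** As $\sigma\to\infty$, $H(\rho)\to1$ in probability for each fixed $\rho<1$. However, $\liminf\mathbb P\{H(1)>\lambda\}>0$ for every $\lambda$.

*Proof.* The variables $D_r=V_r-\pi_\sigma$ are centered and at least $-1/2$. Put $a=R\,\mathbb E\min(D_1^2,|D_1|)$. Splitting at $|D_r|=1$ gives $\mathbb E|\sum_rD_r|\le\sqrt a+2a$. Also $|\log(1+D_r)-D_r|\le C\min(D_r^2,|D_r|)$. Hence
$$\mathbb E|\log H(\rho)|\le C(a+\sqrt a),\qquad a\le R\pi_\sigma^2+R\,\mathbb E\min(V_1^2,V_1). \tag{11}$$
Since $R\le C\sigma e^{9\sigma^2/8}$, we have $R\pi_\sigma^2\to0$. For $\rho<1$, the last term in (11) is at most
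$$R\,\mathbb EV_1^{3/2}\le C\sigma e^{-3(1-\rho^2)\sigma^2/8}\to0 .$$

For $\rho=1$ we have $\log V_1=\sigma(W_1-3\sigma/2)$. So $R$ times the density of $\log V_1$ equals $(3/2+o(1))e^{-3x/2-x^2/(2\sigma^2)}$. Thus $a=O(1)$ and $R\,\mathbb P(V_1>v)\to v^{-3/2}$.

Bound (11) also holds when one factor is omitted. So there is $c_0>0$ such that the product without its $r$th factor is at least $c_0$ with probability at least $3/4$. Take $v=\max(4,\lambda/c_0)$. For each $r$, consider the event that $V_r>v$, all other $V_{r'}\le v$, and the product of the other factors is at least $c_0$. These events are disjoint, and each implies $H(1)>\lambda$. Their total probability is at least $v^{-3/2}(3/4-v^{-3/2})-o(1)$. ∎

Fix $\lambda>1$ and $\epsilon>0$. For $1\le k,l\le N$ put
$$c_l=1+l/N,\qquad\rho_{lk}=1-(1-c_k/c_l)^2 .$$
Then $\rho_{kk}=1$, and $0<\rho_{lk}<1$ for $l\ne k$. Let $H_1,\dots,H_N$ be independent copies of $H$, built from normals $W_{lr}$.

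By Lemma 12 we can choose $N$ so that $\mathbb P\{\max_kH_k(1)>2\lambda\}>1-\epsilon/2$ for all large $\sigma$. Then choose $\sigma\ge1$ so large that, with probability at least $1-\epsilon/2$, all the products $\prod_{l\ne k}H_l(\rho_{lk})$ exceed $1/2$. It follows that
$$\mathbb P\Big\{\max_k\prod_{l=1}^NH_l(\rho_{lk})>\lambda\Big\}>1-\epsilon. \tag{12}$$
From now on $N,\sigma,R$ are fixed.

### 5.2 The data

Put $K=\sigma\sqrt{12NR}$ and $\theta_l=c_lKn^{-1/4}$, and define
$$b_l(x)=\frac\sigma{\sqrt n}\,\frac{e^{1/2}\cos(x-\theta_l)-\cos\theta_l}{1-\cos\theta_l}.$$
Then
$$\beta_l(\theta):=\int b_l(x)\phi(x-\theta)\,dx=\frac\sigma{\sqrt n}\,\frac{\cos(\theta-\theta_l)-\cos\theta_l}{1-\cos\theta_l}.$$
For large $n$, $\|b_l\|_\infty\le6\sigma/K^2\le1/(2NR)$. Moreover,
$$\beta_l(0)=0,\qquad\sqrt n\,\beta_l(\theta_k)\to\sigma\rho_{lk},\qquad\beta_l'(\theta_k)=O(n^{-1/4}),\qquad\beta_l''=O(1). \tag{13}$$

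Give each coordinate $j$ an independent random *type* $A_j\subset\{1,\dots,N\}\times\{1,\dots,R\}$, containing each pair independently with probability $\pi_\sigma$. Give each row $i$ independent fair signs $e_{ilr}$. Conditionally on types and signs, let the $X_{ij}$ be independent with densities
$$\phi(x)\Big(1+\sum_{(l,r)\in A_j}e_{ilr}b_l(x)\Big).$$

For any fixed types, the rows are i.i.d. and every entry is exactly $N(0,1)$. For $j\ne j'$,
$$0\le\operatorname{Cov}(X_{ij},X_{ij'})=\sum_{(l,r)\in A_j\cap A_{j'}}\beta_l'(0)^2\le\frac{4NR\sigma^2}{K^2\sqrt n}\le n^{-1/2}.$$

### 5.3 The tail counts

Condition on the signs and on $A_j=A$. The moment generating function of $X_{ij}$ is $e^{\theta^2/2}m_i(\theta)$, where
$$m_i(\theta)=1+\sum_{(l,r)\in A}e_{ilr}\beta_l(\theta).$$
Let $t_k=\sqrt n\,\theta_k\asymp n^{1/4}$, and let $\tilde{\mathbb E}$ denote expectation after tilting each entry by $\theta_k$. Then
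$$\mathbb P(Z_j\ge t_k\mid e,A)=e^{-t_k^2/2}\prod_im_i(\theta_k)\cdot\tilde{\mathbb E}\big[e^{-t_k(Z_j-t_k)};Z_j\ge t_k\big].$$

By (13), the tilted mean and variance of $Z_j-t_k$ are
$$\frac1{\sqrt n}\sum_i(\log m_i)'(\theta_k)=o_P(1),\qquad 1+\frac1n\sum_i(\log m_i)''(\theta_k)=1+o_P(1),$$
where $o_P$ refers to the signs. The tilted densities are at most $3\phi(x-\theta_k)$. So the Berry–Esseen error is $O_P(n^{-1/2})=o_P(1/t_k)$, and the tilted expectation equals $(1+o_P(1))\phi(0)/t_k$. Therefore
$$\frac{\mathbb P(Z_j\ge t_k\mid e,A)}{\bar\Phi(t_k)}=(1+o_P(1))\prod_im_i(\theta_k).$$

Expand $\log m_i$ to second order. By (13), the central limit theorem and the law of large numbers, the last product converges in law to
$$\prod_{(l,r)\in A}\exp\big(\sigma\rho_{lk}W_{lr}-\sigma^2\rho_{lk}^2/2\big),$$
jointly over the finitely many $k$ and $A$. Averaging over the type gives, jointly in $k$,
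$$\frac{\mathbb P(Z_j\ge t_k\mid e)}{\bar\Phi(t_k)}\ \Longrightarrow\ \prod_lH_l(\rho_{lk}).$$

Given the signs, the columns are i.i.d. So $n_k=\#\{j:Z_j\ge t_k\}$ is conditionally binomial. Since $t_k^2=O(\sqrt n)$ and $\log p/\sqrt n\to\infty$, we have $p\bar\Phi(t_k)\to\infty$. By (12), for large $n$, with probability at least $1-2\epsilon$ some $k$ satisfies
$$n_k\ge\tfrac12\lambda\,p\,\bar\Phi(t_k).$$
These $n_k$ coordinates have one- and two-sided p-values at most $2\bar\Phi(t_k)\le(4/\lambda)n_k/p$. Hence $\mathrm{Simes}(P)\le4/\lambda$ on this event.

The probability bound holds on average over the types, so it holds for some deterministic choice of types. Letting $\lambda\to\infty$ and $\epsilon\to0$ slowly with $n$ proves Theorem 3. ∎

## 6. What remains open

Theorems 2 and 3 determine the critical exponent, but leave the range between $\sqrt n/(\log n)^4$ and $\sqrt n$. The counterexample concerns $z$-tests, and sign or Student tests might tolerate larger $p$. The constant $C_0$ has not been made numerical.

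Theorem 1 answers the constant-one question of [11] to first order in $\alpha$. It does not decide whether $C_0=0$ for two-sided Gaussian tests. Finally, the optimality of $q\log(1/q)$ refers to unrestricted non-null p-values. When the non-nulls are jointly Gaussian mean shifts, the gap to the lower bound of [9] remains.
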